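\documentclass{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sample}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CT}{\mathcal{T}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ac}{ac}

\begin{document}

\title[Deciding Erd\H{o}s--Szekeres-type statements]{Erd\H{o}s--Szekeres-type statements are decidable in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bukh and Matou\v{s}ek found an algorithm which decides whether a finite set of semialgebraic predicates on the real line obeys a theorem of Erd\H{o}s--Szekeres type. The corresponding problem for points in $\RR^d$, $d\geq 2$, was left open. We solve it in all dimensions. More generally, we show that in a semialgebraic family of hypergraphs the members with arbitrarily large cliques form a semialgebraic set of parameters, and that this set can be computed. The same is true over the $p$-adics. The proof replaces the terms of an indiscernible sequence by uniformly definable homogeneous chambers, as in the regularity theory of distal structures. Cliques of these chambers are governed by linear inequalities.
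\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-ary predicate on $\RR^d$} is a first-order formula $\Phi(x_1,\dots,x_k)$ of the real field, where each $x_i$ is a $d$-tuple of variables. Equivalently, it is a Boolean combination of polynomial inequalities with integer coefficients. We always assume $k\geq 2$, as dummy variables can be added. A sequence $a_1,\dots,a_n\in\RR^d$ is a \emph{$\Phi$-clique} if $\Phi(a_{i_1},\dots,a_{i_k})$ holds whenever $i_1<\dots<i_k$. Its terms need not be distinct, unless $\Phi$ says so.

Erd\H{o}s and Szekeres \cite{ES} proved that a long sequence of reals has a long monotone subsequence, and that a large set in general position in the plane has a large subset in convex position. Many theorems of the same shape have been found since. Bukh and Matou\v{s}ek proposed to study all of them at once.

\begin{defn}[\cite{BM}]
A finite set $\{\Phi_1,\dots,\Phi_q\}$ of $k$-ary predicates on $\RR^d$ is \emph{Erd\H{o}s--Szekeres} if for every $n$ there is $N$ such that every sequence of $N$ points in $\RR^d$ has a subsequence of length $n$ which is a $\Phi_i$-clique for some $i$.
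\end{defn}

For each fixed pair $n,N$ this can be checked by Tarski's algorithm. The difficulty lies in the quantifiers over $n$ and $N$. It was overcome in dimension one.

\begin{thm}[Bukh and Matou\v{s}ek \cite{BM}]
There is an algorithm which decides whether a given finite set of predicates on $\RR$ is Erd\H{o}s--Szekeres.
\end{thm}

Their proof extracts from any long sequence of reals a subsequence which grows doubly exponentially after a projective change of coordinate. The case $d\geq2$, which contains the geometric examples, was left open. The growth of $N$ as a function of $n$ has since been studied extensively \cite{CFPSS,EMRS,CST,JT,AT}, but we know of no progress on the decision problem. We settle it.

\begin{thm}\label{thm:ES}
There is an algorithm which, given $d$ and a finite set of predicates on $\RR^d$, decides whether this set is Erd\H{o}s--Szekeres.
\end{thm}

Call a predicate \emph{unbounded} if it has cliques of every finite length. We deduce Theorem~\ref{thm:ES} from a quantifier elimination result. It allows parameters, and it applies equally to the $p$-adic numbers, where predicates and cliques are defined in the same way.

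\begin{thm}\label{thm:main}
Let $\KK$ be $\RR$ or $\QQ_p$. From any formula $\Phi(x_1,\dots,x_k;z)$ in the language of rings one can compute a formula $\Psi(z)$ such that for all $c\in\KK^{|z|}$,
\[
\Phi(x_1,\dots,x_k;c)\text{ is unbounded}\iff \KK\models\Psi(c).
\]
\end{thm}

\begin{sample}
\begin{enumerate}[(i)]
\item The predicate $0\leq x_1\wedge x_1+c<x_2\leq1$ on $\RR$ is unbounded exactly when $c\leq0$. For small $c>0$ it has cliques of length about $1/c$. So $\Psi$ cannot in general be obtained by testing one fixed length.
\item On points $x=(u,w)$ of the plane, the predicate $w_1=w_2\wedge 0<u_1\wedge u_1+1<u_2<w_2$ is unbounded, but has no infinite clique. Thus our problem differs from the elimination of Ramsey quantifiers, which express the existence of infinite cliques (see \cite{Cowles,BGLZ}).
\end{enumerate}
\end{sample}

We also show that doubly exponential sequences suffice to witness unboundedness in every dimension (see Theorem~\ref{thm:canonical} for a more precise version).

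\begin{thm}\label{thm:intro-canonical}
Let $\Phi$ be an unbounded predicate on $\RR^d$, possibly with real parameters. Then there are integers $M$, $e_0$ and $e_1\leq d$ and a semialgebraic map $G\colon\RR^{e_0}\times\RR^{e_1}\to\RR^d$ with the following property. For every $n$ there is a $\Phi$-clique $G(t,t_1),\dots,G(t,t_n)$ in which the coordinates of $t,t_1,\dots,t_n$ are the numbers $2^{M^i}$, $1\leq i\leq e_0+ne_1$, in some order.
\end{thm}

Our proof has a parallel in the work of Chernikov and Starchenko \cite{CS} on distal structures, a class introduced by Simon \cite{Simon} which contains $\RR$ and $\QQ_p$. In such a structure a point can be enclosed in a \emph{chamber}, defined by a fixed formula from boundedly many parameters, which is crossed by none of the sets under consideration. In \cite{CS} this is used to produce uniformly definable homogeneous sets, and the existence of such sets is tied to the behaviour of indiscernible sequences. We construct chambers of this kind explicitly around the terms of an indiscernible sequence. All of them are defined from the same few terms of the sequence, and they differ only in a parameter from the value group of a valuation. This turns the clique problem for points into a clique problem for chambers, and the latter is linear.

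\begin{rem}
Several other ingredients have antecedents. Claim~\ref{claim:basis} is a valuation-theoretic form of P\'or's universality theorem for sequences of vectors \cite{Por}, which answered a question from \cite{BLN}. Reading off the sign of a sum from its dominant term is central to \cite{BM,JT,AT}. Pas's theorem was used in \cite{AGS} to show that valuation images of semialgebraic sets are semilinear. Infinite cliques of linear binary predicates are treated in \cite{BGLZ}. We give proofs of everything we need, apart from the standard results recalled in Section~\ref{sec:prelim}. We do not estimate the running time of the algorithm.
\end{rem}

The paper is organized as follows. Section~\ref{sec:prelim} collects the background. In Section~\ref{sec:chambers} we construct the chambers, and in Section~\ref{sec:linear} we solve the clique problem for linear predicates. These are combined in Section~\ref{sec:elimination}, where we prove Theorems~\ref{thm:ES} and~\ref{thm:main} and give further applications. Theorem~\ref{thm:intro-canonical} is proved in Section~\ref{sec:canonical}.

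\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and definable sets}
We write $[n]=\{1,\dots,n\}$. The letter $\KK$ stands for $\RR$ or $\QQ_p$, in the language of rings. The relation $|x|\leq|y|$ is definable in $\KK$, and the theory of $\KK$ is decidable \cite{Tarski,AK}.

\begin{fact}[\cite{Tarski,Mac}]\label{fact:QE}
From a formula $\Phi(x)$ one can compute an integer $h\geq1$ and finitely many polynomials $P\in\ZZ[x]$ such that, in every $F\succeq\KK$, the truth value of $\Phi(a)$ depends only on the classes of the elements $P(a)$ in $\{0\}\cup F^\times/(F^\times)^h$. The group $F^\times/(F^\times)^h$ is finite, and each class has a representative in $\KK$.
\end{fact}

For $\KK=\RR$ one can take $h=2$, and the class of an element is its sign.

\subsection{The natural valuation}
Let $F$ be a proper elementary extension of $\KK$. The elements $x\in F$ with $|x|\leq|a|$ for some $a\in\KK$ form a henselian valuation ring. Its residue field is $\KK$, and the residue map is the standard part $\st$. We denote the valuation by $v$ and call it the \emph{natural valuation}. Its value group $\Gamma$ is nontrivial and divisible. (In the $p$-adic case, $v$ is obtained by dividing the $p$-adic value group of $F$ by its convex subgroup $\ZZ$.)

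Thus $v(x)>v(y)$ means that $x$ is infinitely smaller than $y$. Whether this holds depends only on the type of $(x,y)$ over $\KK$, and $\st(x)$ depends only on the type of $x$ over $\KK$. If $v(\varepsilon)>0$, then $1+\varepsilon$ is an $h$-th power for every $h$, by Hensel's lemma.

\begin{lem}\label{lem:Hahn}
Let $\KK=\RR$ and $y\in F^e$. There is a basis of $\RR^e$ in which the nonzero coordinates of $y$ have pairwise distinct valuations.
\end{lem}

\begin{proof}
Assume $y\neq0$. Let $t$ be a coordinate of $y$ of largest absolute value, say the $i$-th, and put $u=\st(y/t)$. The $i$-th coordinate of $u$ is $1$. The $i$-th coordinate of $y-tu$ is $0$, and its other coordinates have valuation greater than $v(t)$. Apply induction to $y-tu$ in the $i$-th coordinate hyperplane, and add $u$ to the resulting basis.
\end{proof}

\subsection{Indiscernible sequences}
A sequence $(a_j)_{j\in I}$ of tuples from $F$, indexed by an open interval $I$ of $\QQ$, is \emph{indiscernible} if any two increasing subsequences of the same finite length have the same type over $\KK$. In this case, for any open interval $J\subseteq I$, the sequence $(a_j)_{j\in J}$ is indiscernible over $\KK$ together with all the terms outside $J$. The following is a standard consequence of Ramsey's theorem and compactness.

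\begin{fact}\label{fact:indisc}
An unbounded predicate with parameters in $\KK$ has an indiscernible clique $(a_j)_{j\in\QQ}$ in some proper elementary extension of $\KK$.
\end{fact}

In one variable there are only two nontrivial possibilities.

\begin{lem}\label{lem:onedim}
Let $(x_j)_{j\in I}$ be a nonconstant indiscernible sequence of elements of $F$, and put $\delta(i,j)=v(x_j-x_i)$ for $i<j$. Then one of the following holds.
\begin{enumerate}
\item[(L)] $\delta(i,j)$ depends only on $j$, and is strictly decreasing in $j$.
\item[(R)] $\delta(i,j)$ depends only on $i$, and is strictly increasing in $i$.
\end{enumerate}
\end{lem}

\begin{proof}
The $x_j$ are pairwise distinct. For $i<j<l$, the minimum of $\delta(i,j)$, $\delta(j,l)$, $\delta(i,l)$ is attained at least twice, and the order pattern of these three values is the same for all triples. If $\delta(i,j)$ is strictly largest we get (L), and if $\delta(j,l)$ is strictly largest we get (R). To exclude the other two patterns, take $i<j<l<l'$.

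Suppose that the three values are equal. Then $\alpha=\st\frac{x_j-x_i}{x_l-x_i}$ is neither $0$ nor $1$, and it does not depend on the triple. But
\[
\frac{x_j-x_i}{x_{l'}-x_i}=\frac{x_j-x_i}{x_l-x_i}\cdot\frac{x_l-x_i}{x_{l'}-x_i}
\]
gives $\alpha=\alpha^2$, a contradiction.

Suppose that $\delta(i,l)$ is strictly largest. Then $\delta(i,l')>\delta(i,j)$ and $\delta(j,l')>\delta(j,l)=\delta(i,j)$. This contradicts $x_j-x_i=(x_{l'}-x_i)-(x_{l'}-x_j)$.
\end{proof}

\subsection{Elimination of field quantifiers}
A \emph{linear formula} is a Boolean combination of homogeneous linear inequalities with integer coefficients. The theory of nontrivial divisible ordered abelian groups is complete, and in it every formula is equivalent to a linear one.

An \emph{angular component} on a valued field is a multiplicative map $\ac$ to the residue field which vanishes only at $0$ and agrees with the residue map on units. Every valued field has an elementary extension admitting such a map (see \cite[Section~5]{vdD}). Let $\CT$ be the theory of henselian valued fields with an angular component, with residue field elementarily equivalent to $\KK$, and with nontrivial divisible value group. It has sorts for the field, the residue field and the value group.

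For a tuple $Q$ of polynomials, we apply $\ac$ and $v$ to $Q(x)$ coordinatewise. In the notation $vQ(x)$ we use the convention $v(0)=0$. No information is lost, since vanishing is detected by $\ac$.

\begin{fact}[Pas {\cite[Theorem~4.1]{Pas}}]\label{fact:Pas}
Let $\phi(x,\gamma)$ be a formula in which $x$ ranges over the field and $\gamma$ over the value group. Modulo $\CT$ it is equivalent to a finite disjunction
\[
\bigvee_\alpha\bigl(\rho_\alpha(\ac Q(x))\wedge\theta_\alpha(\gamma,vQ(x))\bigr),
\]
where $Q$ is a tuple of polynomials over $\ZZ$, the $\rho_\alpha$ are mutually exclusive formulas of the residue field, and the $\theta_\alpha$ are linear formulas.
\end{fact}

Since $\CT$ is recursively axiomatized, such a disjunction can be computed by searching through proofs.

We call a model $F$ of $\CT$ \emph{admissible} if $\KK\preceq F$ as fields, $v$ is trivial on $\KK$, and the residue map embeds $\KK$ elementarily into the residue field. In an admissible model, for every tuple $c$ from $\KK$ we have
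\begin{equation}\label{eq:admissible}
vQ(c)=0,\qquad\text{and}\qquad \rho(\ac Q(c))\text{ holds}\iff\KK\models\rho(Q(c)).
\end{equation}
Any proper elementary extension of $\KK$, with its natural valuation, has an elementary extension as a valued field which expands to an admissible model.

\section{Homogeneous chambers for indiscernible sequences}\label{sec:chambers}

We fix a formula $\Phi(x_1,\dots,x_k;z)$ with $|x_i|=d$, and take $h$ and the polynomials $P$ from Fact~\ref{fact:QE}. Let $D\geq1$ bound their degrees, and let $\nu(x)$ be the vector of all monomials of degree at most $D$ in $d$ variables. Let $m$ be the length of $\nu(x)$. Each $P$ can be written as
\[
P(x_1,\dots,x_k;z)=\widetilde P(\nu(x_1),\dots,\nu(x_k);z),
\]
where $\widetilde P$ is linear in each of its first $k$ arguments.

\begin{defn}
Let $F$ be a valued field with value group $\Gamma$. A \emph{frame of rank $r$} is a linearly independent tuple $f=(f_1,\dots,f_r)$ of vectors in $F^m$. For $\gamma=(\gamma^1,\dots,\gamma^r)\in\Gamma^r$, the \emph{chamber} $C(f,\gamma)$ is the set of all $x\in F^d$ such that
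\[
\nu(x)=w_1f_1+\dots+w_rf_r
\]
for some $w_1,\dots,w_r\in(F^\times)^h$ with $v(w_l)=\gamma^l$ for all $l$.
\end{defn}

In the real case, $C(f,\gamma)$ is the preimage under $\nu$ of the part of a simplicial cone where the coordinates have prescribed orders of magnitude. From now on $J$ denotes the interval $(0,1)$ of $\QQ$.

\begin{thm}\label{thm:chambers}
Let $F$ be a proper elementary extension of $\KK$ with its natural valuation, let $(a_j)_{j\in\QQ}$ be an indiscernible sequence in $F^d$, and let $c\in\KK^{|z|}$. Then there are a frame $f$ of some rank $r\in[m]$ and $\gamma_j\in\Gamma^r$, $j\in J$, such that:
\begin{enumerate}
\item $a_j\in C(f,\gamma_j)$ for all $j\in J$;
\item for all $j_1<\dots<j_k$ in $J$, the formula $\Phi(x_1,\dots,x_k;c)$ has a constant truth value on $C(f,\gamma_{j_1})\times\dots\times C(f,\gamma_{j_k})$.
\end{enumerate}
\end{thm}

We first construct the frame. Put $\nu_j=\nu(a_j)$, let $V\subseteq F^m$ be the span of these vectors, and let $r=\dim V$. Choose $r$ coordinates onto which $V$ projects isomorphically, and let $\det$ be the determinant in these coordinates. It is nonzero on some $r$ of the vectors $\nu_j$. By indiscernibility it is nonzero on any $r$ of them with distinct indices.

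For $l\in[r]$ put $l^-=l-r$ and $l^+=l$. Thus $1^-<\dots<r^-$ lie to the left of $J$, and $1^+<\dots<r^+$ lie to its right. Define linear functionals on $V$ by
\[
w_l(y)=\det\bigl(\nu_{1^-},\dots,\nu_{(l-1)^-},\,y,\,\nu_{(l+1)^+},\dots,\nu_{r^+}\bigr),\qquad l\in[r].
\]
They do not vanish at $\nu_j$ for $j\in J$. Since $w_l(\nu_{i^-})$ is zero for $i<l$ and nonzero for $i=l$, they form a basis of the dual of $V$.

\begin{claim}\label{claim:basis}
For $1\leq l<r$, the value $v(w_{l+1}(\nu_j))-v(w_l(\nu_j))$ is strictly decreasing in $j\in J$.
\end{claim}

\begin{proof}
Put $\lambda=l^-$ and $\kappa=(l+1)^+$, and write
\[
[i,i']=\det\bigl(\nu_{1^-},\dots,\nu_{(l-1)^-},\,\nu_i,\nu_{i'},\,\nu_{(l+2)^+},\dots,\nu_{r^+}\bigr).
\]
This is nonzero for distinct $i,i'$ in the interval $(\lambda-1,\kappa+1)$. We have $w_{l+1}(\nu_j)=[\lambda,j]$ and $w_l(\nu_j)=[j,\kappa]$.

Choose rationals $o',o$ with $\lambda-1<o'<o<\lambda$. For $i$ in the interval $I=(o,\kappa+1)$ put $x_i=[o',i]/[o,i]$. This is a fixed rational function of $a_i$ and of terms with indices outside $I$, so $(x_i)_{i\in I}$ is indiscernible. The three-term Pl\"ucker relation gives
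\[
x_i-x_{i'}=\frac{[o',o]\,[i,i']}{[o,i]\,[o,i']}.
\]
In particular the sequence is not constant, and
\[
\frac{w_{l+1}(\nu_j)}{w_l(\nu_j)}=\frac{[o,\lambda]}{[o,\kappa]}\cdot\frac{x_\lambda-x_j}{x_j-x_\kappa}.
\]
In the notation of Lemma~\ref{lem:onedim}, the valuation of this ratio is a constant plus $\delta(\lambda,j)-\delta(j,\kappa)$. In case (L), $\delta(\lambda,j)$ is strictly decreasing and $\delta(j,\kappa)$ is constant. In case (R), $\delta(\lambda,j)$ is constant and $\delta(j,\kappa)$ is strictly increasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chambers}]
Let $A$ consist of $\KK$ and the coordinates of the terms with indices $l^\pm$, $l\in[r]$. The sequence $(a_j)_{j\in J}$ is indiscernible over $A$. Each class modulo $h$-th powers has a representative in $\KK$, so the class of $w_l(\nu_j)$ does not depend on $j\in J$. After multiplying each $w_l$ by an element of $\KK^\times$, we may assume that all the $w_l(\nu_j)$ are $h$-th powers.

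Let $f$ be the basis of $V$ dual to $w_1,\dots,w_r$. Its entries lie in the field generated by $A$. Put $\gamma_j^l=v(w_l(\nu_j))$. Then (1) holds. By Claim~\ref{claim:basis},
\begin{equation}\label{eq:monotone}
\gamma_j^l-\gamma_j^{l'}\text{ is strictly monotone in }j\in J\text{ whenever }l\neq l'.
\end{equation}

For (2), fix $j_1<\dots<j_k$ in $J$ and one of the polynomials $P$. For $\mu\in[r]^k$ put $c_\mu=\widetilde P(f_{\mu_1},\dots,f_{\mu_k};c)$. If $x_i\in C(f,\gamma_{j_i})$ and $\nu(x_i)=\sum_l w_{i,l}f_l$ for $i\in[k]$, then
\begin{equation}\label{eq:expand}
P(x_1,\dots,x_k;c)=\sum_{\mu\in[r]^k}c_\mu\,w_{1,\mu_1}\cdots w_{k,\mu_k}.
\end{equation}
If all $c_\mu$ vanish, then $P$ vanishes on the product of the chambers. Otherwise, the nonzero terms in \eqref{eq:expand} have valuations
\[
v(c_\mu)+\gamma_{j_1}^{\mu_1}+\dots+\gamma_{j_k}^{\mu_k},
\]
which do not depend on the choice of the $x_i$.

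These valuations are pairwise distinct. Indeed, suppose that they agree for some $\mu\neq\mu'$. By indiscernibility over $A$, they then agree for every increasing $k$-tuple from $J$. Choose $i$ with $\mu_i\neq\mu_i'$, and move $j_i$ slightly while keeping the other indices fixed. This contradicts \eqref{eq:monotone}.

Let $\mu$ give the least valuation. On the product of the chambers, $P$ equals $c_\mu w_{1,\mu_1}\cdots w_{k,\mu_k}(1+\varepsilon)$ with $v(\varepsilon)>0$. So it lies in the class of $c_\mu$ modulo $h$-th powers. As this applies to every $P$, Fact~\ref{fact:QE} gives (2).
\end{proof}

\section{Cliques of linear predicates}\label{sec:linear}

In this section $\Lambda(y_1,\dots,y_k)$ is a linear formula with $|y_i|=e$. The existence of a $\Lambda$-clique of a given length does not depend on the nontrivial divisible ordered abelian group in which we look for it. So we may speak of $\Lambda$ being unbounded without specifying the group.

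\begin{thm}\label{thm:linear}
There is an algorithm which decides whether a given linear predicate is unbounded.
\end{thm}

We will show that unboundedness always has a finite certificate of bounded size. Given disjoint finite sets $S_0$ and $S_1$, put
\[
\Xi_n=S_0\cup(S_1\times[n]).
\]
An increasing map $[n']\to[n]$ induces a map $\Xi_{n'}\to\Xi_n$ fixing $S_0$ pointwise.

\begin{defn}
A \emph{scheme} consists of $S_0$, $S_1$ and a linear order $\prec$ on $\Xi_3$ whose pullbacks to $\Xi_2$ along the three increasing maps $[2]\to[3]$ coincide.
\end{defn}

A scheme determines linear orders $\prec$ on all the sets $\Xi_n$, preserved by all the induced maps. To compare two elements of $\Xi_n$, $n\geq3$, pull them back to $\Xi_2$. The result does not depend on the pullback, since the orders induced on $S_0\cup(S_1\times\{j\})$ agree for $j=1,2,3$. Transitivity holds because any three elements lie in a copy of $\Xi_3$.

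Given vectors $u=(u_s)_{s\in S_0\cup S_1}$ in $\RR^e$ and scalars $(\tau_\xi)_{\xi\in\Xi_n}$, consider the sequence
\begin{equation}\label{eq:sequence}
y_j=\sum_{s\in S_0}\tau_su_s+\sum_{s\in S_1}\tau_{(s,j)}u_s,\qquad j\in[n].
\end{equation}
Let $L=L_1(y_1)+\dots+L_k(y_k)$ be one of the linear forms occurring in $\Lambda$. Substituting \eqref{eq:sequence} gives a linear combination of the $\tau_\xi$, $\xi\in\Xi_k$. The coefficient of $\tau_s$ is $\sum_iL_i(u_s)$, and that of $\tau_{(s,i)}$ is $L_i(u_s)$. The \emph{leading sign} of $L$ is the sign of the nonzero coefficient with $\prec$-largest index, or $0$ if all coefficients vanish.

\begin{defn}
A scheme and vectors $u$ form a \emph{certificate} for $\Lambda$ if $\Lambda$ becomes true when each form $L$ is assigned its leading sign.
\end{defn}

For a fixed scheme, being a certificate is expressed by a linear formula in $u$. Hence we can decide whether suitable vectors $u$ exist, and if they do, they can be chosen rational. Up to renaming, there are finitely many schemes with $|S_0|,|S_1|\leq e$. So Theorem~\ref{thm:linear} follows from the next proposition.

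\begin{prop}\label{prop:certificate}
If $\Lambda$ has a certificate, then it is unbounded. If $\Lambda$ is unbounded, then it has a certificate with $|S_0|,|S_1|\leq e$.
\end{prop}

\begin{proof}
Given a certificate and $n\geq k$, let $\tau_\xi=M^i$, where $\xi$ is the $i$-th element of $(\Xi_n,\prec)$. If $M$ is large, then each form $L$ takes its leading sign on every increasing $k$-tuple from \eqref{eq:sequence}. So this sequence is a clique.

Conversely, let $\Lambda$ be unbounded. Apply Fact~\ref{fact:indisc} with $\KK=\RR$ to get an indiscernible clique $(y_j)_{j\in\QQ}$ in $F^e$. By Lemma~\ref{lem:Hahn}, choose a basis $u_1,\dots,u_e$ of $\RR^e$ in which the nonzero coordinates of $y_1-y_0$ have distinct valuations. By indiscernibility, the same holds for $y_j-y_i$ whenever $i<j$.

Let $y_j^s$ be the coordinates of $y_j$ in this basis, and let $S_1$ be the set of those $s\in[e]$ for which $(y_j^s)_j$ is not constant. Each $s\in S_1$ has type (L) or (R) from Lemma~\ref{lem:onedim}. Define $y_*\in F^e$ by setting $y_*^s=y_1^s$ if $s$ has type (R), and $y_*^s=y_0^s$ otherwise. For $s\in S_1$ and $j\in J$ put
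\[
\tau_{(s,j)}=|y_j^s-y_*^s|.
\]
Then $v(\tau_{(s,j)})$ is strictly decreasing in $j$ for type (L), and strictly increasing for type (R). The sign of $y_j^s-y_*^s$ does not depend on $j\in J$, and we absorb it into $u_s$.

Next apply Lemma~\ref{lem:Hahn} to $y_*$, and write $y_*=\sum_{s\in S_0}\tau_su_s$. Here $S_0$ is a new index set of size at most $e$, the $u_s$ are real vectors, and the $\tau_s$ are positive with distinct valuations. Now the equality in \eqref{eq:sequence} holds for all $j\in J$. Since $(y_j)_{j\in J}$ is indiscernible over $\RR$, $y_0$ and $y_1$, the comparison between the valuations of two of the $\tau$'s depends only on the elements of $S_0\cup S_1$ involved and on the relative order of the indices from $J$.

We check that all these valuations are distinct. Suppose $v(\tau_{(s,j)})=v(\tau_\xi)$ with $\xi\neq(s,j)$. If $\xi\in S_0$, or $\xi=(s',j')$ with $j'\neq j$, then the equality persists when $j$ is moved slightly, contradicting monotonicity. Suppose $\xi=(s',j)$. If $s$ and $s'$ have the same type, then the two elements are, up to sign, distinct coordinates of $y_j-y_0$ or of $y_1-y_j$. This contradicts the choice of the basis. If they have different types, then a strictly increasing and a strictly decreasing function agree at all $j\in J$, which is impossible.

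Therefore ordering the $\tau$'s by size, for three indices from $J$, defines a scheme. For any $j_1<\dots<j_k$ in $J$ the corresponding $\tau$'s are ordered as in $\Xi_k$, each being infinitely larger than its predecessors. The coefficients are real, so every form $L$ takes its leading sign at $(y_{j_1},\dots,y_{j_k})$. Since $\Lambda$ holds at this tuple, we have a certificate.
\end{proof}

\section{Eliminating the clique quantifier}\label{sec:elimination}

\subsection{Reduction to linear predicates}
We return to the formula $\Phi(x_1,\dots,x_k;z)$ of Section~\ref{sec:chambers}. For $r\in[m]$, let $\Theta_r(f,z;\gamma_1,\dots,\gamma_k)$ be the formula in the language of valued fields which says:
\begin{quote}
$f$ is a frame of rank $r$, the chambers $C(f,\gamma_1),\dots,C(f,\gamma_k)$ are nonempty, and $\Phi(x_1,\dots,x_k;z)$ holds everywhere on their product.
\end{quote}
We apply Fact~\ref{fact:Pas} twice, suppressing the dependence on $r$. First,
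\begin{equation}\label{eq:first}
\Theta_r\;\leftrightarrow\;\bigvee_\alpha\bigl(\rho_\alpha(\ac Q(f,z))\wedge\theta_\alpha(\gamma_1,\dots,\gamma_k,vQ(f,z))\bigr),
\end{equation}
with mutually exclusive $\rho_\alpha$. Second, we describe the possible values $b$ of $vQ(f,z)$. For each $\alpha$,
\begin{multline}\label{eq:second}
\exists f\,\bigl(\rho_\alpha(\ac Q(f,z))\wedge vQ(f,z)=b\bigr)\\
\leftrightarrow\;\bigvee_\beta\bigl(\sigma_{\alpha\beta}(\ac Q_\alpha(z))\wedge\eta_{\alpha\beta}(b,vQ_\alpha(z))\bigr).
\end{multline}
For each of the finitely many triples $\iota=(r,\alpha,\beta)$, let $\Psi_\iota(z)$ be the ring formula $\sigma_{\alpha\beta}(Q_\alpha(z))$. Let $\Lambda_\iota$ be the following linear predicate in the variables $y_i=(\gamma_i,b_i)$, $i\in[k]$:
\[
b_1=\dots=b_k\;\wedge\;\eta_{\alpha\beta}(b_1,0)\;\wedge\;\theta_\alpha(\gamma_1,\dots,\gamma_k,b_1).
\]
All these formulas can be computed from $\Phi$. Note that $\Lambda_\iota$ does not involve $z$.

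\begin{prop}\label{prop:reduction}
Let $c\in\KK^{|z|}$. The predicate $\Phi(x_1,\dots,x_k;c)$ is unbounded if and only if there is $\iota$ such that $\KK\models\Psi_\iota(c)$ and $\Lambda_\iota$ is unbounded.
\end{prop}

\begin{proof}
Suppose that the predicate is unbounded. Take an indiscernible clique $(a_j)_{j\in\QQ}$ by Fact~\ref{fact:indisc}, and let $r$, $f$ and $(\gamma_j)_{j\in J}$ be given by Theorem~\ref{thm:chambers}. For $j_1<\dots<j_k$ in $J$, the formula $\Phi$ holds at one point of the product of the corresponding chambers, and hence everywhere on it. So $\Theta_r(f,c;\gamma_{j_1},\dots,\gamma_{j_k})$ holds. This remains true in an elementary extension of the valued field, so we may pass to an admissible model.

Exactly one $\alpha$ satisfies $\rho_\alpha(\ac Q(f,c))$. Put $b=vQ(f,c)$. By \eqref{eq:first}, $\theta_\alpha(\gamma_{j_1},\dots,\gamma_{j_k},b)$ holds for all increasing tuples from $J$. By \eqref{eq:second} and \eqref{eq:admissible}, there is $\beta$ such that $\eta_{\alpha\beta}(b,0)$ holds and $\KK\models\Psi_\iota(c)$, where $\iota=(r,\alpha,\beta)$. Thus $(\gamma_j,b)_{j\in J}$ is an infinite $\Lambda_\iota$-clique in the value group, and $\Lambda_\iota$ is unbounded.

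Conversely, suppose that $\KK\models\Psi_\iota(c)$ and that $\Lambda_\iota$ is unbounded. Let $n\geq k$ and let $F$ be an admissible model. Take a $\Lambda_\iota$-clique $(\gamma_j,b_j)_{j\in[n]}$ in its value group. Since $k\geq2$, all the $b_j$ are equal to the same $b$, and $\eta_{\alpha\beta}(b,0)$ holds. By \eqref{eq:second} and \eqref{eq:admissible}, there is $f$ in $F$ with $\rho_\alpha(\ac Q(f,c))$ and $vQ(f,c)=b$. By \eqref{eq:first}, $\Theta_r(f,c;\gamma_{j_1},\dots,\gamma_{j_k})$ holds for all $j_1<\dots<j_k$ in $[n]$.

Choosing one point in each chamber $C(f,\gamma_j)$, we obtain a clique of length $n$ for $\Phi(x_1,\dots,x_k;c)$ in $F$. As $\KK\preceq F$, there is such a clique in $\KK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Theorem~\ref{thm:linear} to find all $\iota$ for which $\Lambda_\iota$ is unbounded, and let $\Psi$ be the disjunction of the corresponding formulas $\Psi_\iota$. It has the required property by Proposition~\ref{prop:reduction}.
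\end{proof}

\subsection{Applications}
The first corollary contains Theorem~\ref{thm:ES}. We use the same definition of an Erd\H{o}s--Szekeres set over $\QQ_p$ as over $\RR$.

\begin{cor}
Given formulas $\Phi_i(x_1,\dots,x_k;z)$, $i\in[q]$, one can compute a formula defining the set of all $c\in\KK^{|z|}$ for which $\{\Phi_i(x_1,\dots,x_k;c):i\in[q]\}$ is Erd\H{o}s--Szekeres. In particular, for predicates without parameters this property is decidable.
\end{cor}

\begin{proof}
Let $\Phi=\neg\Phi_1\wedge\dots\wedge\neg\Phi_q$, and fix $c$. A $\Phi$-clique contains no $\Phi_i$-clique of length $k$. So if $\Phi$ is unbounded, the set is not Erd\H{o}s--Szekeres.

Suppose that $\Phi$ has no clique of length $n_0$. Colour each increasing $k$-tuple of a sequence by the least $i$ for which $\Phi_i$ holds, or by $0$ if there is none. By Ramsey's theorem, a sufficiently long sequence has a monochromatic subsequence of length $\max(n,n_0)$, and its colour is not $0$. So the set is Erd\H{o}s--Szekeres.

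It remains to apply Theorem~\ref{thm:main} to $\Phi$. If there are no parameters, we obtain a sentence, and the theory of $\KK$ is decidable.
\end{proof}

Next, the optimal constants in statements of this type are algebraic.

\begin{cor}
Let $g\colon(\RR^d)^k\to\RR$ be a function definable without parameters. Then
\[
g_\infty=\lim_{n\to\infty}\ \sup_{a_1,\dots,a_n\in\RR^d}\ \min_{i_1<\dots<i_k}g(a_{i_1},\dots,a_{i_k})
\]
is an algebraic number or $\pm\infty$, and it can be computed exactly from $g$.
\end{cor}

\begin{proof}
The limit exists in $[-\infty,\infty]$, as the sequence is nonincreasing. The predicate $g>c$ is unbounded for $c<g_\infty$, and is not unbounded for $c>g_\infty$. So $g_\infty$ is the supremum of the set defined by the formula $\Psi$ from Theorem~\ref{thm:main}.
\end{proof}

Many configurations in bipartite graphs are cliques in disguise. Recall that a relation $E(x,y)$ is \emph{stable} if for some $n$ there are no $a_1,b_1,\dots,a_n,b_n$ such that $E(a_i,b_j)$ holds exactly when $i<j$.

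\begin{cor}
Given a formula $E(x,y;z)$, one can compute formulas defining the following subsets of $\KK^{|z|}$:
\begin{enumerate}
\item the set of $c$ for which $E(x,y;c)$ is stable;
\item the set of $c$ for which the bipartite graph $E(x,y;c)$ omits some finite complete bipartite graph.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to binary predicates in $(x,y)$ and $(x',y')$, and negate the result. For (1), the predicate says that $E(x,y')$ holds while $E(x,y)$, $E(x',y)$ and $E(x',y')$ fail. For (2), it says that $x\neq x'$, $y\neq y'$ and all four instances of $E$ hold.
\end{proof}

\section{Canonical cliques}\label{sec:canonical}

In this section $\KK=\RR$. Theorem~\ref{thm:intro-canonical} follows from the next statement, by taking $t_\xi=2^{M^i}$ for the $i$-th element $\xi$ of $\Xi_n$.

\begin{thm}\label{thm:canonical}
Suppose that $\Phi(x_1,\dots,x_k;c)$ is an unbounded predicate on $\RR^d$. Then there are a scheme with $|S_1|\leq d$, a semialgebraic map $G\colon\RR^{S_0}\times\RR^{S_1}\to\RR^d$ and an integer $M\geq2$ with the following property. Let $t_\xi\geq2^M$, $\xi\in\Xi_n$, be real numbers such that $t_{\xi'}\geq t_\xi^M$ whenever $\xi\prec\xi'$. Then the points
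\begin{equation}\label{eq:canonical}
a_j=G\bigl((t_s)_{s\in S_0},(t_{(s,j)})_{s\in S_1}\bigr),\qquad j\in[n],
\end{equation}
form a clique.
\end{thm}

\begin{proof}
Take $\iota=(r,\alpha,\beta)$ from Proposition~\ref{prop:reduction}, and a certificate for $\Lambda_\iota$ with rational vectors $u_s$. We make two adjustments. First, add to $S_0$ a new $\prec$-least element with $u_s=0$, so that $S_0\neq\emptyset$. Second, delete from $S_1$ every $s$ for which $u_s$ lies in the span of the vectors $u_{s'}$, $s'\in S_1$, with $(s,1)\prec(s',1)$. No leading sign changes: if $L_i(u_s)\neq0$ for such an $s$, then $L_i(u_{s'})\neq0$ for some $s'$ with $(s,i)\prec(s',i)$. The vectors $u_s$, $s\in S_1$, are now linearly independent.

For $n\geq0$ let $F_n$ be the real closure of $\RR(T_\xi:\xi\in\Xi_n)$, ordered so that each indeterminate $T_\xi$ exceeds all real polynomials in the preceding ones. We give $F_n$ its natural valuation. The elements $\tau_\xi=-v(T_\xi)$ form a $\QQ$-basis of the value group. Each is positive and exceeds all integer multiples of the preceding ones.

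Define $\ac(x)=\st(x/X)$ for $x\neq0$, where $X$ is the monomial in the $T_\xi$, with rational exponents, such that $v(X)=v(x)$. This makes $F_n$ an admissible model. An increasing map $[n']\to[n]$ induces an embedding $F_{n'}\to F_n$ over $F_0$ which respects $v$ and $\ac$. By Fact~\ref{fact:Pas}, it preserves all formulas whose free variables range over the field and the value group.

Formula \eqref{eq:sequence} defines tuples $y_j=(\gamma_j,b_j)$, $j\in[k]$, in the value group of $F_k$. All the forms in $\Lambda_\iota$ take their leading signs at $(y_1,\dots,y_k)$, so $\Lambda_\iota$ holds there. In particular $b_1=b_2$, and hence the $b$-part of $u_s$ vanishes for every $s\in S_1$. So the common value $b$ of the $b_j$ lies in the value group of $F_0$.

Applying \eqref{eq:second} in $F_0$, we find $f$ in $F_0$ with $\rho_\alpha(\ac Q(f,c))$ and $vQ(f,c)=b$. By \eqref{eq:first}, $\Theta_r(f,c;\gamma_1,\dots,\gamma_k)$ holds in $F_k$. The chamber $C(f,\gamma_1)$ is nonempty in $F_k$ and is defined over $F_1$, so it contains a point $\bar a_1\in F_1^d$. We can write
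\[
\bar a_1=G\bigl((T_s)_{s\in S_0},(T_{(s,1)})_{s\in S_1}\bigr)
\]
for some semialgebraic map $G$ over $\RR$. Let $\bar a_j$ be the image of $\bar a_1$ under the embedding $F_1\to F_k$ induced by $1\mapsto j$. Then $\bar a_j\in C(f,\gamma_j)$, and therefore $\Phi(\bar a_1,\dots,\bar a_k;c)$ holds in $F_k$.

By Tarski's theorem, this last assertion is a Boolean combination of sign conditions on finitely many real polynomials in $(T_\xi)_{\xi\in\Xi_k}$. The sign of each polynomial in $F_k$ is that of its lexicographically leading coefficient. If $M$ is large enough, it has the same sign at every real point $(t_\xi)_{\xi\in\Xi_k}$ satisfying the growth conditions of the theorem. These conditions are inherited along the induced maps $\Xi_k\to\Xi_n$. Hence \eqref{eq:canonical} is a clique for every $n$.

It remains to bound $|S_1|$. As $f$ is a frame over $F_0$, the coordinates of $\gamma_1$ are valuations of elements of $F_0(\bar a_1)$. The vectors $u_s$, $s\in S_1$, are linearly independent and their $b$-parts vanish. So, modulo the value group of $F_0$, the coordinates of $\gamma_1$ span a $\QQ$-vector space of dimension $|S_1|$. Elements whose valuations are linearly independent modulo the value group of $F_0$ are algebraically independent over $F_0$. Since $F_0(\bar a_1)$ has transcendence degree at most $d$ over $F_0$, we get $|S_1|\leq d$.
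\end{proof}

\begin{rem}
The proof of Theorem~\ref{thm:chambers} uses that the predicate is given by polynomials, through the multilinear expansion \eqref{eq:expand}. We do not know whether the set of parameters with arbitrarily large cliques is definable in other distal expansions of the real field, such as $\RR_{\mathrm{an}}$ or $\RR_{\exp}$.
\end{rem}

\end{document}
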